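\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bP}{\mathbf{P}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
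\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Norm}{N}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Elliptic units and the $\mu$-invariant\\ at non-split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be an imaginary quadratic field, $K_\infty$ its $\Z_p^2$-extension, and $F$ a finite abelian extension of $K$. We prove that the $\mu$-invariant of $FK_\infty/F$ is zero for every prime $p$. This was known for primes that split in $K$; the inert and ramified cases are new. As corollaries, all but finitely many $\Z_p$-extensions of $F$ inside $FK_\infty$ have $\mu=0$, and the $\mu$-conjecture assumed by Johnson-Leung and Kings in their proof of the equivariant main conjecture is true.
\end{abstract}

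\tableofcontents

\section{Introduction}

This paper proves the vanishing of the two-variable $\mu$-invariant for abelian extensions of an imaginary quadratic field, with no condition on the prime. The invariant measures the growth of class numbers. If $\cF/F$ is a $\Z_p^d$-extension of a number field, and $F_n$ is the layer with group $(\Z/p^n)^d$, then Cuoco and Monsky \cite{CM}, extending Iwasawa's formula, showed that
\begin{equation}\label{E:growth}
\ord_p\#\Cl(F_n)=\bigl(\mu p^n+\lambda n+O(1)\bigr)p^{(d-1)n}.
\end{equation}
Iwasawa conjectured that $\mu=0$ for the cyclotomic $\Z_p$-extension, which would imply $\mu=0$ for every $\cF$ containing it. Ferrero and Washington \cite{FW} proved this for $F$ abelian over $\Q$, and Sinnott \cite{Si} found a second proof using rational functions on the multiplicative group in characteristic $p$.

The next case is that of a field $F$ abelian over an imaginary quadratic field $K$, with $\cF=FK_\infty$, where $K_\infty$ is the $\Z_p^2$-extension of $K$. When $p$ splits in $K$, the vanishing of $\mu$ follows from the work of Gillard \cite{Gi} and Schneps \cite{Sc}, who applied Sinnott's method to $p$-adic $L$-functions of ordinary elliptic curves. The split primes $2$ and $3$ were treated in \cite{OV} and \cite{CrM}. When $p$ is inert or ramified the curves are supersingular, these $p$-adic $L$-functions are not available, and the problem has remained open. Johnson-Leung and Kings \cite{JK} isolated it as the hypothesis under which they prove the equivariant main conjecture for $K$. Bullach and Hofer \cite{BH} assume a hypothesis of the same kind in their work on Tamagawa numbers. We will show (Theorem \ref{T:main}) that
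\[
\mu(FK_\infty/F)=0\quad\text{for every finite abelian $F/K$ and every prime $p$.}
\]
The same holds for Galois $p$-extensions of such fields $F$.

In place of a $p$-adic $L$-function we use the \emph{elliptic units} themselves. Rubin's Euler system bound \cite{Ru} reduces the theorem to showing that finitely many conjugates of an elliptic unit are independent modulo $p$-th powers, high enough in the tower. The tower has two variables, but at a non-split prime it is cut out by a formal group in one variable. A relation modulo $p$-th powers therefore gives a linear relation between logarithmic derivatives on this formal group. We regard it as a relation between rational functions on an abelian variety, and show that their poles cannot cancel.

The comparison of poles is Sinnott's idea, in the elliptic form due to Gillard and Schneps. Logarithmic derivatives of elliptic units go back to Coates--Wiles \cite{CW} and Robert \cite{Ro}. What we add is that the comparison works in height two, despite the extra endomorphisms of a supersingular curve, and that its conclusion is exactly what is needed over $K_\infty$. The recent preprint \cite{Pre} proves cyclotomic $\mu=0$ statements for a fixed elliptic curve over $\Q$ at all but finitely many primes, including supersingular ones. Our theorem covers all characters of $K$ and all primes, but it allows finitely many exceptional $\Z_p$-extensions inside $FK_\infty$, and we do not prove Iwasawa's cyclotomic conjecture for $F$.

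\section{Notation and Definitions}

Throughout, $K\subset\C$ is an imaginary quadratic field with ring of integers $\cO$, algebraic closure $\overline K\subset\C$ and absolute Galois group $G_K$. We write $K(\fm)$ for the ray class field modulo $\fm$ and $\sigma_\fb$ for the Artin symbol of an ideal $\fb$. Fix a prime $p$ and an embedding $\overline K\hookrightarrow\C_p$, and let $\fp$ be the induced prime of $K$. We allow $p$ to split, since this costs nothing.

Put $\Gamma=\Gal(K_\infty/K)\cong\Z_p^2$. The extension $K_\infty/K$ is unramified outside $p$. It contains the cyclotomic $\Z_p$-extension, so every finite prime has infinite decomposition group in $\Gamma$. For a finite extension $F/K$ we put $F_\infty=FK_\infty$ and $\Gamma_F=\Gal(F_\infty/F)$, an open subgroup of $\Gamma$.

Let $\cF/F$ be a $\Z_p^d$-extension with group $\cG$, and let $M$ run over its finite layers. The module $X(\cF)=\varprojlim\Cl(M)\otimes\Z_p$ is finitely generated and torsion over $\Z_p[[\cG]]$ \cite{Gr}. The number $\mu=\mu(\cF/F)$ in (\ref{E:growth}) is the length of its localization at the prime ideal $(p)$. By Nakayama's lemma, a finitely generated $\Z_p[[\cG]]$-module $Y$ satisfies
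\begin{equation}\label{E:nakayama}
Y_{(p)}=0\iff Y/pY\text{ is torsion over }\F_p[[\cG]].
\end{equation}

The letter $S$ denotes a finite set of finite primes of $K$ containing those above $p$, and $G_{F,S}$ is the Galois group of the maximal extension of $F$ unramified outside $S$. If $V$ is a finitely generated $\Z_p$-module with a continuous action of $G_{F,S}$, we put
\[
H^i_S(\cF/F,V)=\varprojlim_M H^i(G_{M,S},V)=H^i\bigl(G_{F,S},V\otimes\Z_p[[\cG]]\bigr),
\]
where Galois acts on $\Z_p[[\cG]]$ by the inverse of the tautological character. These are finitely generated $\Z_p[[\cG]]$-modules \cite[Chapters 4 and 8]{Ne}. Since $F$ is totally imaginary, $G_{F,S}$ has $p$-cohomological dimension at most $2$, also for $p=2$ \cite[\S8.3]{NSW}. Thus $H^2$ is right exact. In particular,
\begin{align}
H^2_S(\cF/F,V)/p&=H^2_S(\cF/F,V/pV),\label{E:modp}\\
H^2_S(\cF/F,V)\otimes_{\Z_p[[\cG]]}\Z_p[[\cG']]&=H^2_S(\cF'/F,V)\label{E:descent}
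\end{align}
for every $\Z_p^e$-subextension $\cF'/F$ with group $\cG'$.

Finally, $\widehat E$ is the formal group of an elliptic curve $E$, and $\widehat\beta$ is the map of formal groups induced by a homomorphism $\beta$. Over a field, $\widehat\beta=0$ only if $\beta=0$.

\section{Sinnott's method}

We give the method of \cite{Si}, \cite{Gi} and \cite{Sc} in a form which makes no assumption on heights.

\subsection{Formal subgroups}

Let $k$ be an algebraically closed field and $\cH$ a formal group over $k$ with coordinate ring $k[[Z]]$. Suppose given elliptic curves $C_1,\ldots,C_r$ over $k$ and isomorphisms $\iota_i:\cH\to\widehat C_i$. Together they define a morphism
\[
\iota:\Spec k[[Z]]\longrightarrow C_1\times\cdots\times C_r.
\]
Let $A$ be the Zariski closure of its image, with the reduced structure. It is an integral variety through the origin, and $\iota^*$ embeds its function field $k(A)$ in $k((Z))$.

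\begin{lem}\label{L:closure}
$A$ is an abelian subvariety.
\end{lem}
\begin{proof}
Let $U\subset A$ be an affine neighborhood of the origin. Then $k[U]\to k[[Z]]$ is injective, and hence so is
\[
k[U]\otimes_k k[U]\to k[[Z_1]]\otimes_k k[[Z_2]]\to k[[Z_1,Z_2]].
\]
So $\iota\times\iota:\Spec k[[Z_1,Z_2]]\to A\times A$ has dense image. Its composite with addition is $\iota(Z_1+_\cH Z_2)$, which factors through $A$. Therefore $A+A\subset A$. For $a\in A(k)$ the inclusion $a+A\subset A$ is an equality by dimension, so $-a\in A$.
\end{proof}

\subsection{Poles}

\begin{defn}
We say that $\iota_i$ and $\iota_j$ are \emph{commensurable} if there are an isogeny $\beta:C_i\to C_j$ and an integer $m\geq1$ such that $\widehat\beta\circ\iota_i=[m]\circ\iota_j$.
\end{defn}

\begin{prop}\label{P:poles}
Suppose that no two of $\iota_1,\ldots,\iota_r$ are commensurable. Let $\eta_i$ be a rational differential on $C_i$. If $\sum_i\iota_i^*\eta_i=0$, then none of the $\eta_i$ has a pole.
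\end{prop}
\begin{proof}
Fix a non-zero invariant differential $\omega$ on $\cH$. Let $\omega_i$ be the invariant differential on $C_i$ with $\iota_i^*\omega_i=\omega$, and write $\eta_i=f_i\omega_i$. Then $\sum_i f_i\circ\iota_i=0$. The projections $\pi_i:A\to C_i$ are non-constant homomorphisms, hence surjective. Since $\iota^*$ is injective,
\begin{equation}\label{E:relation}
\sum_i f_i\circ\pi_i=0\quad\text{in }k(A).
\end{equation}

Let $B_i$ be the reduced identity component of $\ker\pi_i$, an abelian subvariety of codimension one in $A$. The $B_i$ are distinct. Indeed, if $B_i=B_j$, then $\pi_i$ and $\pi_j$ induce isogenies $\pi_i'$ and $\pi_j'$ on the elliptic curve $A/B_i$. With $\beta=\pi_j'\circ(\pi_i')^\vee$ and $m=\deg\pi_i'$ we get $\beta\circ\pi_i=m\pi_j$, so $\iota_i$ and $\iota_j$ are commensurable.

Suppose that $f_i$ has a pole at $x$. Let $D$ be an irreducible component of $\pi_i^{-1}(x)$. It is a coset of $B_i$, and $f_i\circ\pi_i$ has a pole along it. For $j\neq i$ the map $\pi_j$ is not constant on $D$, because $B_i\not\subset B_j$. So $f_j\circ\pi_j$ is regular at the generic point of $D$. This contradicts (\ref{E:relation}).
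\end{proof}

\section{Elliptic units and power series}

\subsection{Elliptic units}

By a \emph{CM curve} we mean an elliptic curve over an extension of $K$, with an action of $\cO$ which induces the natural action on its Lie algebra. All homomorphisms between CM curves are $\cO$-linear, and any two CM curves over $\overline K$ are isogenous. A \emph{pair of level $\fm$} is a CM curve over $\overline K$ together with a point whose annihilator is $\fm$. We use the following parts of the main theorem of complex multiplication (see \cite[\S15.3]{Ka} and \cite[II.1]{dS}).
\begin{itemize}
\item[(a)] An element of $G_K$ fixes the isomorphism class of a pair of level $\fm$ if and only if it fixes $K(\fm)$. For $\fb$ integral and prime to $\fm$, the symbol $\sigma_\fb$ takes the class of $(\C/\fm,1)$ to that of $(\C/\fb^{-1}\fm,1)$.
\item[(b)] If $\cO^\times\to(\cO/\fm)^\times$ is injective, a pair of level $\fm$ has no non-trivial automorphisms and has a model over $K(\fm)$.
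\end{itemize}

Fix an ideal $\ff$ prime to $\fp$. We require that $\ff$ be divisible by a rational integer $N\geq3$ prime to $p$ and, if $p$ splits, by $\overline\fp$. Then (b) applies to all multiples of $\ff$. Fix also an integer $c>1$ prime to $6p\ff$.

For an elliptic curve $E$ over any base, Kato \cite[Proposition 1.3]{Ka} constructs a canonical unit $\theta_E$ on $E\smallsetminus E[c]$ with divisor
\begin{equation}\label{E:divisor}
\operatorname{div}\theta_E=c^2(0)-E[c].
\end{equation}
It is compatible with base change, and the norm along an isogeny $E\to E'$ of degree prime to $c$ takes $\theta_E$ to $\theta_{E'}$.

\begin{defn}
For a multiple $\fm$ of $\ff$ prime to $c$, the \emph{elliptic unit} of level $\fm$ is $z(\fm)=\theta_{\C/\fm}(1)\in K(\fm)^\times$.
\end{defn}

The norm relations are classical; we recall the proof to fix the normalization.

\begin{lem}\label{L:norm}
For a prime $\fq\nmid c$,
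\[
\Norm_{K(\fm\fq)/K(\fm)}z(\fm\fq)=
\begin{cases}z(\fm)&\text{if }\fq\mid\fm,\\ z(\fm)^{1-\sigma_\fq^{-1}}&\text{if }\fq\nmid\fm.\end{cases}
\]
\end{lem}
\begin{proof}
The isogeny $\C/\fm\fq\to\C/\fm$ gives $z(\fm)=\prod_x\theta_{\C/\fm\fq}(x)$, where $x$ runs over $1+\fm$ modulo $\fm\fq$. By (a), the factors with $x\notin\fq$ are the conjugates of $z(\fm\fq)$ under $\Gal(K(\fm\fq)/K(\fm))$. If $\fq\nmid\fm$ there is one further factor, with $x\in\fq$. It is the image of $z(\fm)$ under $\sigma_{x\fq^{-1}}$, which equals $\sigma_\fq^{-1}$ on $K(\fm)$.
\end{proof}

Choose a generator $\varpi$ of a positive power of $\fp$ with $\varpi\equiv1\pmod\ff$. For $n\geq1$ put
\[
L_n=K(\ff\varpi^n),\qquad z_n=z(\ff\varpi^n),\qquad L_\infty=\bigcup_n L_n.
\]
The abelian group $\Gal(L_\infty/K)$ has an open subgroup isomorphic to $\cO_\fp$. So its torsion subgroup $\Delta$ is finite and $L_\infty^\Delta\subset K_\infty$, with equality when $p$ does not split.

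Let $(E,\tau)$ be a model of $(\C/\ff,1)$ over $K(\ff)$, and let $P_n$ be the point $\varpi^{-n}-1$ of $E$. Since $1-\varpi^n$ lies in $\ff$ and is prime to $\fp$, the point $P_n$ generates $E[\varpi^n]$. Also $\varpi P_{n+1}=P_n$. Thus $\bP=(P_n)$ is a basis of the $\cO_\fp$-module $\varprojlim E[\varpi^n]$. Rescaling the lattice gives
\begin{equation}\label{E:unit}
z_n=\theta_E(\tau+P_n).
\end{equation}
By (a) and (b), an element of $G_K$ fixes the isomorphism class of the triple $(E,\tau,\bP)$ if and only if it fixes $L_\infty$. The same is true of each conjugate triple.

\subsection{Power series from units}

We want to express all the conjugates $z_n^\delta$, for $\delta\in\Delta$, through power series on the single formal group $\widehat E$. An example shows what to expect. Let $K$ have class number one and let $p\geq5$ be inert. The conjugates are then
\[
\theta_E(a\tau+\zeta P_n),\qquad a\in(\cO/\ff)^\times,\quad\zeta\in\cO_\fp^\times,\quad \zeta^{p^2-1}=1.
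\]
Changing $a$ translates the divisor of the function. Changing $\zeta$ applies an automorphism of $\widehat E$, and if $\zeta\notin\cO^\times$ this automorphism does not come from the curve, even modulo $p$.

In general, divide $\Delta$ into subsets $\Delta_1,\ldots,\Delta_r$ according to the isomorphism class of $(E^\delta,\bP^\delta)$. For each $i$, lift one element of $\Delta_i$ to $\sigma_i\in G_K$ and put $(E_i,\bP_i)=(E^{\sigma_i},\bP^{\sigma_i})$. The curve $E_i$ and all its $\ff$-torsion points are defined over $K(\ff)$. For $\delta\in\Delta_i$, the conjugate of $(E,\tau,\bP)$ by $\delta$ is isomorphic to
\[
(E_i,\tau_\delta,\bP_i)
\]
for a generator $\tau_\delta$ of $E_i[\ff]$. Different elements of $\Delta$ give non-isomorphic triples, so the points $\tau_\delta$, for $\delta\in\Delta_i$, are distinct.

Let $\breve K\subset\C_p$ be the completed maximal unramified extension of $K_\fp$, with ring of integers $W$ and residue field $k=\overline\F_p$. It contains $K(\ff)$. A CM curve has potentially good reduction, and the curves $E$ and $E_i$ have rational $N$-torsion. So they have good reduction over $W$ \cite[\S2]{ST}. A bar will denote reduction to $k$. An element of $\cO\smallsetminus\fp$ acts invertibly on the Lie algebra over $W$, and so is an \'etale isogeny. Hence reduction is injective on
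\begin{equation}\label{E:torsion}
E_i[c\ff]=E_i[c]\oplus E_i[\ff].
\end{equation}

We also need the following standard facts (\cite{LT}; \cite[I.1 and II.1.10]{dS}). The formal group $\widehat E$ is a Lubin--Tate formal $\cO_\fp$-module over $W$, with torsion $E[\fp^\infty]$, and likewise for $\widehat E_i$. Any two such formal modules are isomorphic over $W$. If $Z$ is a parameter on $\widehat E$, then $Z_n=Z(P_n)$ is a uniformizer of $\breve K(P_n)$, which is totally ramified over $\breve K$ of degree $e_n=\#(\cO/\varpi^n)^\times$. Its ring of integers $W_n=W[Z_n]$ therefore satisfies
\begin{equation}\label{E:truncation}
W_n/\fp W_n=k[[Z]]/(Z^{e_n}).
\end{equation}

Choose isomorphisms of formal $\cO_\fp$-modules $\iota_i:\widehat E\to\widehat E_i$ over $W$. After multiplying by elements of $\cO_\fp^\times$, we may assume that $\iota_i(\bP)=\bP_i$. For $\delta\in\Delta_i$ define
\[
g_\delta(Z)=\theta_{E_i}\bigl(\tau_\delta+\iota_i(Z)\bigr).
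\]
By (\ref{E:torsion}) the point $\overline\tau_\delta$ lies outside $\overline E_i[c]$, so $g_\delta\in W[[Z]]^\times$. Conjugating (\ref{E:unit}), we obtain
\begin{equation}\label{E:series}
z_n^\delta=g_\delta(Z_n)\qquad\text{for all }n\geq1.
\end{equation}

\subsection{Independence modulo $p$-th powers}

To apply Proposition \ref{P:poles} we must show that the maps $\overline\iota_i$ are not commensurable. We treat isogenies in characteristic zero first, and then reduce the general case to this one.

\begin{lem}\label{L:charzero}
Let $\alpha:E_i\to E_j$ be an isogeny over $\overline K$. If $\alpha(\bP_i)=u\bP_j$ with $u\in\cO$, then $i=j$.
\end{lem}
\begin{proof}
The kernel of an isogeny $\alpha$ of CM curves is the $\fd(\alpha)$-torsion for a unique ideal $\fd(\alpha)$. This ideal is multiplicative under composition and unchanged by conjugation by $G_K$.

Choose $\sigma\in G_K$ lifting an element of $\Delta$ such that $(E_j,\bP_j)=(E_i^\sigma,\bP_i^\sigma)$. Put $s=\#\Delta$. Then $\sigma^s$ fixes $L_\infty$, so there is an isomorphism $\epsilon:E_i^{\sigma^s}\to E_i$ taking $\bP_i^{\sigma^s}$ to $\bP_i$. The endomorphism
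\[
\epsilon\circ\alpha^{\sigma^{s-1}}\circ\cdots\circ\alpha^\sigma\circ\alpha
\]
of $E_i$ takes $\bP_i$ to $u^s\bP_i$, so it equals $u^s$. Hence $\fd(\alpha)^s=(u)^s$ and $\fd(\alpha)=(u)$. It follows that $\alpha=\alpha'\circ u$ for an isomorphism $\alpha':E_i\to E_j$, and $\alpha'(\bP_i)=\bP_j$. By the definition of the sets $\Delta_i$, we have $i=j$.
\end{proof}

\begin{prop}\label{P:incommensurable}
No two of $\overline\iota_1,\ldots,\overline\iota_r$ are commensurable.
\end{prop}
\begin{proof}
Suppose that $\widehat\beta\circ\overline\iota_i=[m]\circ\overline\iota_j$ for an isogeny $\beta:\overline E_i\to\overline E_j$ and some $m\geq1$. Choose any isogeny $\alpha:E_i\to E_j$ over $\overline K$. The absolute Galois group of $\breve K$ acts trivially on the $\ell$-adic Tate modules of both curves for $\ell\neq p$. So $\alpha$ is defined over $\breve K$, and it extends over $W$.

Write $\alpha(\bP_i)=u\bP_j$ with $u\in\cO_\fp$. The power series $\widehat\alpha\circ\iota_i$ and $[u]\circ\iota_j$ agree at every $Z_n$, so they are equal by Weierstrass preparation. Consider
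\[
\gamma=m\,\overline\alpha\circ\beta^\vee\in\End(\overline E_j).
\]
On formal groups we have
\[
\widehat\gamma\circ\overline\iota_j=\widehat{\overline\alpha}\circ\widehat{\beta^\vee}\circ\widehat\beta\circ\overline\iota_i=[u\deg\beta]\circ\overline\iota_j .
\]
Thus $\widehat\gamma=[u\deg\beta]$. It commutes with $\cO$, and therefore so does $\gamma$. The algebra $\End(\overline E_j)\otimes\Q$ is either $K$ or a quaternion algebra over $\Q$, and in both cases $K$ is its own centralizer. Since $\gamma$ is integral, $\gamma\in\cO$.

The ring $\cO_\fp$ acts faithfully on the formal group of $\overline E_j$, because each non-zero element divides a power of the isogeny $\varpi$. We conclude that $u\deg\beta=\gamma\in\cO$. Lemma \ref{L:charzero}, applied to $(\deg\beta)\alpha$, gives $i=j$.
\end{proof}

\begin{thm}\label{T:independence}
For all sufficiently large $n$, the elements $z_n^\delta$, for $\delta\in\Delta$, are linearly independent in the $\F_p$-vector space $L_n^\times/(L_n^\times)^p$.
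\end{thm}
\begin{proof}
Put $h_\delta=\overline g_\delta'/\overline g_\delta\in k[[Z]]$.

\medskip
\noindent{\bf Claim:} The series $h_\delta$ are linearly independent over $k$.
\medskip

Suppose that $\sum_\delta a_\delta h_\delta=0$. Writing $t_x$ for translation by $x$, this says that
\[
\sum_i\overline\iota_i^{\,*}\eta_i=0,\qquad\text{where}\quad
\eta_i=\sum_{\delta\in\Delta_i}a_\delta\,t_{\overline\tau_\delta}^*\bigl(d\log\theta_{\overline E_i}\bigr).
\]
By Propositions \ref{P:poles} and \ref{P:incommensurable}, no $\eta_i$ has a pole. By (\ref{E:divisor}), the term of $\eta_i$ indexed by $\delta$ is regular outside $\overline E_i[c]-\overline\tau_\delta$. These cosets are disjoint, because the $\tau_\delta$ are distinct and reduction is injective on (\ref{E:torsion}). If $Q$ is a non-zero point of $\overline E_i[c]$, the residue of $\eta_i$ at $Q-\overline\tau_\delta$ is therefore $-a_\delta$. So every $a_\delta$ vanishes, which proves the claim.

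Since $\Delta$ is finite and $e_n\to\infty$, the $h_\delta$ remain independent modulo $Z^{e_n-1}$ for large $n$. By (\ref{E:truncation}), the rule $g(Z_n)\mapsto\overline g'/\overline g$, for $g\in W[[Z]]^\times$, is a well-defined homomorphism
\[
W_n^\times\longrightarrow k[[Z]]/(Z^{e_n-1}).
\]
Extend it to $\breve K(P_n)^\times$ by sending $Z_n$ to $0$. It kills $p$-th powers, and by (\ref{E:series}) it sends $z_n^\delta$ to $h_\delta$. Since $L_n\subset\breve K(P_n)$ by (a), the theorem follows.
\end{proof}

\section{The Euler system}

\subsection{Rubin's bound}

Let $\F$ be a finite field of characteristic $p$ and $R$ its ring of Witt vectors. Let $\chi:G_{K,S}\to\F^\times$ be a character, which we identify with its Teichm\"uller lift. Put
\[
T=\Z_p(1)\otimes R(\chi^{-1}),\qquad\overline T=T/pT,\qquad T^\vee=\Hom(T,\mu_{p^\infty}),
\]
and $\Lambda=R[[\Gamma]]$, $\Omega=\F[[\Gamma]]$.

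We recall the results of \cite[Chapter 2]{Ru} for this $T$. Let $\fn$ be an ideal divisible by $p$ and by the primes where $\chi$ ramifies. Let $\cK$ be an abelian extension of $K$ containing $K_\infty$ and $K(\fq)$ for all primes $\fq\nmid\fn$. An \emph{Euler system} is a family of classes $\kappa_M\in H^1(M,T)$, indexed by the finite extensions $M$ of $K$ in $\cK$, such that
\begin{equation}\label{E:euler}
\Cor_{M'/M}\kappa_{M'}=\prod_\fq\bigl(1-\chi(\sigma_\fq)^{-1}\sigma_\fq^{-1}\bigr)\kappa_M
\end{equation}
whenever $M\subset M'$. The product is over the primes $\fq\nmid\fn$ which ramify in $M'$ but not in $M$. Norm-compatible classes in $K_\infty/K$ are unramified outside $p$ \cite[Appendix B.3]{Ru}. So the classes with $M\subset K_\infty$ define an element
\[
\kappa_\infty\in\varprojlim_M H^1(M,T)=H^1_S(K_\infty/K,T).
\]

Let $\Sel(M)\subset H^1(M,T^\vee)$ be the group of classes which are trivial at the places above $p$ and lie in the local subgroup $H^1_f$ at all other places. At a place not above $S$, this local condition says that the class is unramified \cite[\S1.3]{Ru}. Let $Y$ be the Pontryagin dual of $\varinjlim_{M\subset K_\infty}\Sel(M)$, a finitely generated $\Lambda$-module.

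\begin{thm}[Rubin]\label{T:rubin}
Let $\kappa$ be an Euler system, and let $\phi:H^1_S(K_\infty/K,T)\to\Lambda$ be a $\Lambda$-linear map with $\phi(\kappa_\infty)\neq0$. Then $Y$ is torsion, and its characteristic ideal divides $\phi(\kappa_\infty)$.
\end{thm}
\begin{proof}
See \cite[Theorems 2.3.2 and 2.3.3]{Ru}. Since $T$ has rank one, the hypothesis $\mathrm{Hyp}(K_\infty,T)$ of those theorems is satisfied by the identity element of the Galois group, for every $p$.
\end{proof}

\subsection{The Euler system modulo $p$}

Choose the ideal $\ff$ of \S4.1 to be divisible also by the prime-to-$\fp$ part of the conductor of $\chi$, and then choose $c$. Take $\fn=cp\ff$, and let $\cK$ be the maximal abelian extension of $K$ unramified at the primes dividing $c$. Fix a basis $e$ of $R(\chi^{-1})$.

Given $M\subset\cK$, let $\fm$ be a common multiple of $\ff\fp$ and the conductors of $\chi$ and $M$, with no further prime factors. Identifying $z(\fm)$ with its Kummer class, we define
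\[
\kappa_M=\Cor_{K(\fm)/M}\bigl(z(\fm)\otimes e\bigr).
\]
The first case of Lemma \ref{L:norm} shows that this does not depend on $\fm$. The second gives (\ref{E:euler}), since $z^{\sigma^{-1}}\otimes e=\chi(\sigma)^{-1}\sigma^{-1}(z\otimes e)$. This is the usual Euler system of elliptic units, twisted by $\chi$ as in \cite[\S2.4]{Ru}.

\begin{prop}\label{P:nonzero}
The image of $\kappa_\infty$ in $H^1_S(K_\infty/K,\overline T)$ is not zero.
\end{prop}
\begin{proof}
Take $n$ so large that $\chi$ factors through $\Gal(L_n/K)$, that $\Delta$ injects into this group, and that Theorem \ref{T:independence} applies. The field $M=L_n^\Delta$ lies in $K_\infty$, and $\kappa_M=\Cor_{L_n/M}(z_n\otimes e)$. Reduce this class modulo $p$ and restrict it to $L_n$. The result is
\[
\sum_{\delta\in\Delta}z_n^\delta\otimes\chi(\delta)^{-1}e\ \in\ L_n^\times\otimes\F e=H^1(L_n,\overline T),
\]
which is non-zero by Theorem \ref{T:independence}.
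\end{proof}

From this we will deduce the cohomological form of our result.

\begin{thm}\label{T:cohomology}
Let $V$ be a finitely generated $\Z_p$-module with a continuous action of $G_{K,S}$. Suppose that the action on the semisimplification of $V/pV$ is abelian. Then
\[
H^2_S(K_\infty/K,V)_{(p)}=0.
\]
That is, $H^2_S(K_\infty/K,V)$ is a torsion $\Z_p[[\Gamma]]$-module with $\mu$-invariant zero.
\end{thm}

The proof needs a lemma, which uses that $\Gamma$ has rank two.

\begin{lem}\label{L:torsionfree}
We have $H^0_S(K_\infty/K,\overline T)=0$, and $H^1_S(K_\infty/K,\overline T)$ is a torsion-free $\Omega$-module.
\end{lem}
\begin{proof}
Put $\mathbb T=\overline T\otimes_\F\Omega$, a free $\Omega$-module of rank one, and let $f\in\Omega$. The subgroup of $G_{K,S}$ acting trivially on $\overline T$ has index prime to $p$, so it surjects onto $\Gamma$. Hence $H^0(G_{K,S},\mathbb T/f\mathbb T)$ is killed by the maximal ideal of $\Omega\cong\F[[X_1,X_2]]$. If $f$ divides both $X_1x$ and $X_2x$, then $f$ divides $x$, by unique factorization. So this $H^0$ vanishes. The case $f=0$ is the first assertion. For $f\neq0$, the cohomology sequence of
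\[
0\to\mathbb T\xrightarrow{\,f\,}\mathbb T\to\mathbb T/f\mathbb T\to0
\]
shows that $f$ acts injectively on $H^1(G_{K,S},\mathbb T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cohomology}]
By (\ref{E:nakayama}) and (\ref{E:modp}), we must show that $H^2_S(K_\infty/K,V/pV)$ is torsion over $\F_p[[\Gamma]]$. After extending scalars to a large enough finite field $\F$, the module $V/pV$ has a filtration with one-dimensional quotients. Each of these has the form $\overline T$ for some $\chi$. It therefore suffices to show that $H^2_S(K_\infty/K,\overline T)$ is torsion over $\Omega$.

Put $H=H^1_S(K_\infty/K,T)$. Lemma \ref{L:torsionfree} and the sequence $0\to T\to T\to\overline T\to0$ show that $H$ has no $p$-torsion and that $H/pH$ is torsion-free over $\Omega$. So $H_{(p)}$ is free over the discrete valuation ring $\Lambda_{(p)}$, and Proposition \ref{P:nonzero} gives $\kappa_\infty\notin pH_{(p)}$. Some linear form on $H_{(p)}$ then takes $\kappa_\infty$ to $1$. Clearing denominators, we obtain $\phi:H\to\Lambda$ with $\phi(\kappa_\infty)\notin p\Lambda$. By Theorem \ref{T:rubin}, $Y_{(p)}=0$, so $Y/pY$ is torsion over $\Omega$.

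For a finite layer $M$ of $K_\infty/K$, let $\Ker^1(M)\subset H^1(G_{M,S},T^\vee[p])$ and $\Ker^2(M)\subset H^2(G_{M,S},\overline T)$ be the subgroups of classes which are trivial at all places above $S$. They are dual to each other by Poitou--Tate duality, with restriction adjoint to corestriction \cite[\S8.6]{NSW}. Since $\chi$ has order prime to $p$, the group $H^0(M,T^\vee)$ is $0$ or $T^\vee$, and so is divisible. Hence $\Ker^1(M)$ injects into $\Sel(M)[p]$. Dually, $\varprojlim\Ker^2(M)$ is a quotient of $Y/pY$, and is torsion over $\Omega$.

For each $v\in S$, choose $\gamma_v\neq1$ in the decomposition group of $v$ in $\Gamma$. For $w\mid v$, the group $H^2(M_w,\overline T)$ is dual to $H^0(M_w,\F(\chi))$. As $M_w/K_v$ is a $p$-extension, this group is zero unless $\chi$ is trivial on the decomposition group at $v$. In either case $\gamma_v$ acts trivially on it. So the non-zero element $\prod_{v\in S}(\gamma_v-1)$ of $\Omega$ maps $H^2_S(K_\infty/K,\overline T)$ into $\varprojlim\Ker^2(M)$, and the former module is torsion.
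\end{proof}

The theorem applies, for instance, to the Tate module of an elliptic curve over $K$ with complex multiplication by an order of $K$, whatever its reduction at $p$.

\section{$\mu$-invariants}

Call a finite extension $F/K$ \emph{admissible} if the Galois group of its normal closure over $K$ has commutator subgroup a $p$-group. Abelian extensions of $K$ are admissible, and so are their finite Galois $p$-extensions.

\begin{thm}\label{T:main}
Let $K$ be any imaginary quadratic field, $p$ any prime, and $F/K$ an admissible extension.
\begin{enumerate}
\item $\mu(FK_\infty/F)=0$. More generally, $\mu(\cF/F)=0$ for every $\Z_p^d$-extension $\cF$ of $F$ containing $K_\infty$.
\item $\mu(\cF/F)=0$ for all but finitely many $\Z_p$-extensions $\cF$ of $F$ contained in $FK_\infty$.
\end{enumerate}
\end{thm}

We obtain this by applying Theorem \ref{T:cohomology} to an induced module. Take $S$ to contain the primes ramified in $F/K$.

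\begin{prop}\label{P:induced}
$H^2_S(F_\infty/F,\mu_p)$ is torsion over $\F_p[[\Gamma_F]]$.
\end{prop}
\begin{proof}
Let $V=\Ind_F^K\mu_p=\mu_p\otimes\F_p[G_K/G_F]$. A normal $p$-subgroup of a finite group acts trivially on every semisimple module in characteristic $p$. So $V$ satisfies the hypothesis of Theorem \ref{T:cohomology}, and $H^2_S(K_\infty/K,V)$ is torsion over $\F_p[[\Gamma]]$. This ring is finite and free over $\F_p[[\Gamma_F]]$, so the module is torsion over $\F_p[[\Gamma_F]]$ too. By Shapiro's lemma it equals $H^2(G_{F,S},\mu_p\otimes\F_p[[\Gamma]])$, which is a direct sum of copies of $H^2_S(F_\infty/F,\mu_p)$.
\end{proof}

The passage to class groups is standard.

\begin{lem}\label{L:classgroups}
Let $\cF/F$ be a $\Z_p^d$-extension with group $\cG$, in which no prime above $S$ splits completely. If $H^2_S(\cF/F,\mu_p)$ is torsion over $\F_p[[\cG]]$, then $\mu(\cF/F)=0$.
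\end{lem}
\begin{proof}
For each finite layer $M$, the Kummer sequence embeds the $S$-class group of $M$, taken modulo $p$, in $H^2(G_{M,S},\mu_p)$. This gives exact sequences of finite groups, compatible with norms,
\[
\bigoplus_{w\mid S}\F_p\cdot w\longrightarrow\Cl(M)/p\longrightarrow H^2(G_{M,S},\mu_p).
\]
For each prime $v$ of $F$ above $S$, choose $\gamma_v\neq1$ in its decomposition group in $\cG$. The first term is killed by $\prod_v(\gamma_v-1)$, a non-zero element of $\F_p[[\cG]]$. Passing to the limit, we see that $X(\cF)/p$ is torsion. Now apply (\ref{E:nakayama}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose first that $\cF\supset F_\infty$, and let $\cG=\Gal(\cF/F)$. The kernel $I$ of $\F_p[[\cG]]\to\F_p[[\Gamma_F]]$ is a prime ideal. By (\ref{E:descent}), Proposition \ref{P:induced} and Nakayama's lemma, the localization of $H^2_S(\cF/F,\mu_p)$ at $I$ is zero. So this module is torsion. No finite prime splits completely in $\cF$, and Lemma \ref{L:classgroups} proves the first statement.

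For the second, choose a non-zero $f\in\F_p[[\Gamma_F]]$ which kills $H^2_S(F_\infty/F,\mu_p)$. Let $\cF\subset F_\infty$ be a $\Z_p$-extension of $F$, and let $\gamma$ be a topological generator of $\Gal(F_\infty/\cF)$. The kernel of the map from $\F_p[[\Gamma_F]]$ to $\F_p[[\Gal(\cF/F)]]$ is the height one prime $(\gamma-1)$, and this prime determines $\cF$. So $\gamma-1$ divides $f$ for only finitely many $\cF$. Moreover, each prime above $S$ has infinite decomposition group in $\Gamma_F$, and so splits completely in at most one $\cF$. For every other $\cF$, formula (\ref{E:descent}) shows that $H^2_S(\cF/F,\mu_p)$ is killed by the non-zero image of $f$, and Lemma \ref{L:classgroups} applies.
\end{proof}

Combining the theorem with (\ref{E:growth}) bounds the class numbers.

\begin{cor}
If $F/K$ is admissible and $F_n$ is the layer of $FK_\infty/F$ with group $(\Z/p^n)^2$, then $\ord_p\#\Cl(F_n)=O(np^n)$.
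\end{cor}

We end with the statement conjectured by Johnson-Leung and Kings, from which they deduce the equivariant main conjecture for $K$ in \cite{JK}.

\begin{cor}
Let $\fm$ be any non-zero ideal of $\cO$, and put $\cG=\Gal(K(\fm p^\infty)/K)$. Then the module
\[
\varprojlim_n H^2_{\textup{\'et}}\bigl(\cO_{K(\fm p^n)}[1/p\fm],\Z_p(1)\bigr)
\]
vanishes after localization at every height one prime of $\Z_p[[\cG]]$ containing $p$.
\end{cor}
\begin{proof}
The field $K(\fm p^\infty)$ is finite over $K_\infty$, so it equals $F_\infty$ for $F=K(\fm p^n)$ with $n$ large. Let $S$ be the set of primes dividing $p\fm$. The module in question is $H^2_S(F_\infty/F,\Z_p(1))$. By Proposition \ref{P:induced}, (\ref{E:modp}) and (\ref{E:nakayama}), it is killed by some $f\in\Z_p[[\Gamma_F]]$ not divisible by $p$. The ring $\Z_p[[\cG]]$ is finite and free over $\Z_p[[\Gamma_F]]$. So a height one prime containing $p$ meets $\Z_p[[\Gamma_F]]$ exactly in $(p)$, and does not contain $f$.
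\end{proof}

\end{document}
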